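\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\begin{document}

\begin{center}
\Large\bf Birational rigidity of Fano fibre spaces\\ with many degenerate fibres
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{quote}\small
We extend Sarkisov's theorem on conic bundles to fibres and bases of arbitrary dimension: a Fano fibre space with a birationally rigid generic fibre and a large divisor of degenerate fibres is birationally rigid. For non-singular fibre spaces into del Pezzo surfaces of degree $\le3$, double spaces and hypersurfaces of index one, we give a numerical criterion with no conditions of general position. The $K$-condition is shown to be necessary and sufficient for pencils of hypersurfaces of degree $\ge30$, and insufficient for pencils of cubic surfaces.

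Bibliography: 23 titles.
\end{quote}
\vspace{0.5cm}

{\bf Introduction}\vspace{0.3cm}

Let $\pi\colon V\to S$ be a surjective morphism of non-singular complex projective varieties, $s=\dim S\ge1$, whose generic fibre $X$ is a Fano variety over $\C(S)$ of dimension $n\ge1$ and Picard number one. We call $V/S$ a {\it Fano fibre space}; nothing is assumed about its special fibres. The problem is to decide when $V/S$ is {\it birationally rigid}, by which we mean the following:

(a) every dominant rational map $V\dashrightarrow S'$ with an irreducible uniruled general fibre factors through $\pi$;

(b) every birational map of $V$ onto a Mori fibre space $V'/S'$ induces a birational map of the bases, and the generic fibre of $V'/S'$ is isomorphic to $X$.

In particular, such a variety $V$ is not rational. The fibre $X$ itself is {\it birationally rigid} if a birational self-map takes any mobile linear system on $X$ to a system $\Sigma\equiv-mK_X$ for which $(X,\frac1m\Sigma)$ is canonical. It is {\it superrigid} if no self-map is needed. Del Pezzo surfaces of degree $\le3$ and Picard number one are rigid [18]. In dimension $\ge3$, non-singular double spaces and hypersurfaces of index one are superrigid [15, 17].

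One expects $V/S$ to be rigid when $X$ is rigid and the family is sufficiently twisted. For $n=1$ this is Sarkisov's theorem [3]: a standard conic bundle with discriminant $\Delta$, over a base of any dimension, is rigid if $|4K_S+\Delta|\ne\emptyset$. For $n\ge2$ the known results are much narrower. Over $\PP^1$ they cover del Pezzo fibrations [4, 7] and many higher-dimensional families in general position, see [17]. Over larger bases Pukhlikov [5, 6] treated double spaces, hypersurfaces and complete intersections. There every fibre has to satisfy conditions of general position, and $s$ is at most about $n^2/2$. For del Pezzo fibrations with $s\ge2$ I know of no general rigidity theorem; stable irrationality of very general members of many families is proved in [10].

We say that $X$ has {\it bad reduction} along a prime divisor $T\subset S$ if it does not extend to a smooth family of Fano varieties over $\cO_{T,S}$. For instance, this is so if the monodromy around $T$ acts non-trivially on the cohomology of the fibre.

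{\bf Theorem 1.} {\it For every $n$ there is a number $c(n)\ge2$ with the following property. Let $V/S$ be a Fano fibre space with a birationally rigid generic fibre $X$ of dimension $n$. Let $\Delta\subset S$ be a reduced divisor, along each component of which $X$ has bad reduction. Assume that for some $c\ge c(n)$ the pair $(S,\frac1c\Delta)$ is canonical and the class
$$cK_S+\Delta$$
is pseudoeffective. Then $V/S$ is birationally rigid.}

The pair is canonical if $\Delta$ has normal crossings, as in Sarkisov's theorem. The number $c(n)$ does not depend on $S$ or on its dimension, but we do not compute it. Explicit bounds are obtained for the following Fano fibre spaces:

(I) divisors of relative degree $N\ge3$ in a $\PP^N$-bundle;

(II) double covers of a $\PP^n$-bundle, $n\ge2$, branched over a divisor of relative degree $2n$;

(III) divisors in a $\PP(1,1,2,3)$-bundle, given locally over $S$ by an equation $w^2=y^3+\phi_4(x_0,x_1)y+\phi_6(x_0,x_1)$.

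All bundles are Zariski locally trivial. In each case $\cE=\pi_*\cO(-K_{V/S})$ is locally free, and the coordinates of weight one form a local basis. Put
$$e=\operatorname{rk}\cE,\qquad \Lambda=-\tfrac1e\,c_1(\cE).$$
In case (I) the discriminant has class $(N+1)(N-1)^N\Lambda$.

{\bf Theorem 2.} {\it A Fano fibre space of type {\rm(I)}, {\rm(II)} or {\rm(III)} is birationally rigid if $cK_S+\Lambda$ is pseudoeffective, where

$c=d+1$ for del Pezzo surfaces of degree $d=1,2,3$;

$c=4$ for double spaces of dimension $n\ge3$;

$c=3$ for hypersurfaces of degree $N\ge14$;

$c$ is an absolute constant for hypersurfaces of degree $4\le N\le13$.}

For example, for any $s$, {\it every} non-singular hypersurface of bidegree $(l,3)$ in $\PP^s\times\PP^3$ with $l\ge4(s+1)$ is rigid, since here $\Lambda=\cO(l)$.

Over $\PP^1$ we obtain an exact answer. The {\it $K$-condition} says that $-K_V$ is not in the interior of the mobile cone.

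{\bf Theorem 3.} {\it A Fano fibre space $V/\PP^1$ of type {\rm(I)} with $N\ge30$ is birationally rigid if and only if it satisfies the $K$-condition.}

Grinenko conjectured the same criterion for non-singular pencils of cubic surfaces ([7], [8, Conjecture 26]). Example 3.1 disproves this conjecture. A singular counterexample of degree 2 was given in [9].

The obstacle to the usual method is that it excludes maximal singularities fibre by fibre, and so needs multiplicity bounds at the worst point of the worst fibre. This is how [2, Proposition 3.3] led to the problem studied in [1]. As explained in [1], the multiplicity of a solution in a generic $a$-parameter family of systems can be of order $2^{\sqrt a}$. Moreover, for large $s$ arbitrarily bad fibres must occur.

We do not exclude the maximal singularities. Instead, we use them to build a vector bundle of anticanonical sections on the base. If $K_{V/S}+D$ is a pull-back from the base, then
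$$q\Bigl(K_{V/S}+\frac{q+1}{q}D\Bigr)$$
equals $-K_{V/S}$ up to a pull-back. So weak positivity of direct images applies to the {\it anti}canonical class, provided $\frac{q+1}qD$ is log canonical on the generic fibre. The positivity of this bundle bounds the discriminant.

The fibre product argument is Viehweg's [11]. Codogni and Patakfalvi [14] used it in a related way to prove positivity of the anticanonical class of K-stable families. The link between non-rigidity and boundedness appears, for threefolds, in [8]. The use of multiplier ideals in \S3 follows de Fernex [15] and Zhuang [16].

Theorem 1 is proved in \S1 and Theorem 2 in \S2. In \S3 we establish the bounds for log canonical thresholds used there, prove Theorem 3 and discuss sharpness.

\vspace{0.7cm}
{\bf \S1. The method of direct images}\vspace{0.3cm}

In this section we attach to a mobile linear system a divisor $P$ on a model of the base, and estimate $P$ from below.

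{\bf 1.1. Reduction to linear systems.} Let $\Sigma$ be a mobile linear system on $V$ with $\Sigma|_X\equiv-mK_X$. We call it {\it untwisted} if $m>0$ and $(X,\frac1m\Sigma|_X)$ is canonical. On a non-singular model $W\to V$ on which the strict transform of $\Sigma$ is free, let $M_W$ be its class divided by $m$. Whether $K_W+M_W$ is pseudoeffective does not depend on $W$.

{\bf Proposition 1.1.} {\it If $X$ is birationally rigid and $K_W+M_W$ is pseudoeffective for every untwisted system, then $V/S$ is birationally rigid.}

{\bf Proof.} (a) Let $\Sigma$ be the pull-back of a very ample system on $S'$. If $m=0$, the map factors through $\pi$. If $m>0$, we apply a self-map of $X$ and assume that $\Sigma$ is untwisted. On a general fibre of $W\to S'$ the class $K_W+M_W$ restricts to the canonical class of a uniruled variety. This is not pseudoeffective, a contradiction.

(b) By (a), $\C(S')\subset\C(S)$. Take a very ample system $|-m'K_{V'}+A|$, with $A$ pulled back from an ample divisor on $S'$. Let $\Sigma$ be its strict transform, which we may assume untwisted, and let $W$ dominate $V$ and $V'$. Pushing $K_W+M_W$ down to $V'$ and restricting to a general fibre, we get $m\le m'$. Since $V'$ is terminal,
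$$K_W+\frac m{m'}M_W\sim_\Q\frac1{m'}A+\sum a_iE_i,\qquad a_i>0,$$
where the $E_i$ are all the divisors exceptional over $V'$. Push this down to $V$ and restrict to $X$, where $A$ is trivial. We find that $m=m'$ and that no $E_i$ is a divisor on $X$.

Suppose $\dim S'<s$. The strict transform $H'$ on $V'$ of a very ample system on $S$ is non-trivial on a general fibre of $V'/S'$. So $H'+\ell A$ is ample for $\ell\gg0$, and its pull-back to $X$ is big. But this pull-back is trivial, since no $E_i$ is a divisor on $X$. Thus $\dim S'=s$ and $\C(S')=\C(S)$. The generic fibres are isomorphic by the Noether--Fano inequality over this field. Q.E.D.

{\bf Proposition 1.2.} {\it There is an integer $q\ge1$, depending only on $n$, such that for every untwisted system the pair $(X,\frac{q+1}{qm}\Sigma|_X)$ is log canonical. One can take $q=d$ for del Pezzo surfaces of degree $d\le3$, $q=3$ for double spaces of index one, and $q=2$ for hypersurfaces of degree $N\ge14$ in $\PP^N$.}

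The proof is postponed to \S3. From now on we fix an untwisted system $\Sigma$ and such an integer $q$.

{\bf 1.2. The divisor $P$.} Let $W_0$ be a model on which $\Sigma$ is free. By flattening [11, Lemma 7.3], there are birational morphisms $\sigma\colon B\to S$ and $W\to W_0$ of non-singular projective varieties such that $\pi$ induces a morphism $\rho\colon W\to B$, and every divisor whose image in $B$ has codimension $\ge2$ is exceptional over $W_0$.

On the generic fibre of $\rho$, the class $K_W+M_W$ is represented by an effective divisor exceptional over $X$. Extend it to a $\Q$-divisor representing $K_{W/B}+M_W$. For each prime divisor $T\subset B$, subtract the largest multiple of $\rho^*T$, possibly negative, which leaves the coefficients of the components dominating $T$ non-negative. We obtain
$$K_{W/B}+M_W\sim_\Q\rho^*P+G_W.$$
The negative part of $G_W$ is exceptional over $W_0$, and each $T$ is dominated by a prime divisor $E_T$ whose coefficient in $G_W$ is zero. Pushing down to $W_0$ and using Proposition 1.1, we see that
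\begin{equation}\label{goal}
\mbox{\it it suffices to prove that $K_B+P$ is pseudoeffective.}
\end{equation}

All but finitely many $E_T$ are divisors on $V$, and all of them are vertical, that is, do not dominate the base. So there is a non-singular projective model $U\to V$, with a morphism $h\colon U\to B$ and the same generic fibre $X$, on which every $E_T$ is a divisor. Let $D$ be the average of many general members of the strict transform of $\Sigma$ on $U$, divided by $m$. Then $(X,\frac{q+1}qD|_X)$ is log canonical and
\begin{equation}\label{basic}
K_{U/B}+D\sim_\Q h^*P+G,
\end{equation}
where $G$ is vertical and its support contains no $E_T$.

Let $G^+$ be the round-up of the positive part of $(q+1)G$, and set
$$\cF_k=h_*\cO_U\bigl(k(G^+-K_{U/B})\bigr).$$
The generic fibre of $\cF_k$ is $H^0(X,-kK_X)$; denote its dimension by $r_k$. A function on $B$ with a pole along $T$ has a pole along $E_T$. Therefore
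\begin{equation}\label{triv}
h_*\cO_U(\ell G^+)=\cO_B\quad\mbox{for all }\ell\ge0.
\end{equation}

{\bf 1.3. Weak positivity.} We use the following theorem of Viehweg, Campana and Fujino, in the form [12, Theorem D]. Let $Z\to B$ be a fibration of non-singular projective varieties, $(Z,\Theta)$ a log canonical pair, and $L\sim_\Q k(K_{Z/B}+\Theta)$ an integral divisor, where $k\ge1$ is an integer. Then the direct image of $\cO(L)$ is weakly positive.

Below, $B^\circ\subset B$ is an open set whose complement has codimension $\ge2$.

{\bf Lemma 1.1.} {\it Let $\varphi\colon Z\to B^\circ$ be a projective morphism from a Gorenstein variety, with a smooth geometrically connected generic fibre. Let $\Theta$ be an effective $\Q$-Cartier divisor, log canonical on that fibre, and let $L\sim_\Q k(K_{Z/B}+\Theta)$ be Cartier. If $Q$ is a divisor on $B$ and there is a non-zero map $\varphi_*\cO(L)\to\cO(Q)|_{B^\circ}$, then $Q$ is pseudoeffective.}

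{\bf Proof.} Resolve $Z$ by $\mu\colon Z'\to Z$ without changing the generic fibre, and replace $L$ by $kK_{Z'/B}+\mu^*(L-kK_{Z/B})$. By the trace map $\mu_*\omega_{Z'}^k\to\omega_Z^k$ (see [12, \S2.2]), this replaces $\varphi_*\cO(L)$ by a subsheaf of the same rank. Next compactify, adding to $L$ a large divisor over $B\setminus B^\circ$ so that $\Theta$ stays effective. Finally, pass to a log resolution and discard the integral part of the vertical boundary. The pair is now log canonical, and we have again passed to a subsheaf of the same rank on $B^\circ$. It is weakly positive and maps non-trivially to $\cO(Q)$. Hence $Q$ is pseudoeffective. Q.E.D.

Shrink $B^\circ$ so that $h$ is flat over it and the finitely many sheaves $\cF_k$ that we use are locally free. The $j$-fold fibre product $h_j\colon U^{(j)}\to B^\circ$ is flat with integral generic fibre $X^j$, and it is a local complete intersection. So $U^{(j)}$ is a Gorenstein variety. For a divisor $A$ on $U$, let $A^{(j)}$ be the sum of its $j$ pull-backs. Then $K_{U^{(j)}/B}=K_{U/B}^{(j)}$. Also
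$$h_{j*}\cO(A^{(j)})=(h_*\cO(A))^{\otimes j}$$
whenever $h_*\cO(A)$ is locally free, by flat base change and the projection formula. Recall that a product of log canonical pairs is log canonical.

{\bf 1.4. Two estimates.} We bound $\cF_k$ in terms of $P$, first from below and then from above.

{\bf Proposition 1.3.} {\it If there is a non-zero map $\cF_k^{\otimes j}\to\cO(Q)$ over $B^\circ$, then $Q+jk(q+1)P$ is pseudoeffective.}

{\bf Proof.} Passing to a tensor power, we may assume that $jP$ is integral. Put
$$\Theta=\frac{q+1}qD+\frac1q\bigl(G^+-(q+1)G\bigr).$$
This divisor is effective, and log canonical on $X$. By (\ref{basic}),
$$G^+-K_{U/B}+(q+1)h^*P\sim_\Q q(K_{U/B}+\Theta).$$
So the Cartier divisor $L=k(G^+-K_{U/B})^{(j)}+jk(q+1)h_j^*P$ is $\Q$-linearly equivalent to $kq(K_{U^{(j)}/B}+\Theta^{(j)})$. Its direct image is $\cF_k^{\otimes j}\otimes\cO(jk(q+1)P)$, and Lemma 1.1 applies. Q.E.D.

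{\bf Proposition 1.4.} {\it If $-kK_X$ is very ample, then $CP-c_1(\cF_k)$ is pseudoeffective, where $C>0$ depends only on $k$, $q$ and the Hilbert polynomial of $-K_X$.}

{\bf Proof.} Put $j=r_k$. The inclusion $\det\cF_k\subset\cF_k^{\otimes j}$ gives an effective divisor
$$\Gamma\sim k(G^+-K_{U/B})^{(j)}-h_j^*c_1(\cF_k)$$
on $U^{(j)}$. Its multiplicities on $X^j$ do not exceed its degree $\mu=(-kK_{X^j})^{nj}\ge k$. So $(X^j,\frac1\mu\Gamma)$ is log canonical. Put $t=1/((q+1)\mu)$ and $\Theta=(1-tk)D^{(j)}+t\Gamma$. Then
$$0\le\Theta\le\frac q{q+1}\cdot\frac{q+1}qD^{(j)}+\frac1{q+1}\cdot\frac1\mu\Gamma,$$
so that $\Theta$ is log canonical on $X^j$. By (\ref{basic}),
$$K_{U^{(j)}/B}+\Theta\sim_\Q h_j^*Q+G',\qquad Q=(1-tk)jP-t\,c_1(\cF_k),$$
where $G'=((1-tk)G+tkG^+)^{(j)}\le(G^+)^{(j)}$ is vertical. By (\ref{triv}), for sufficiently divisible $\ell$ the direct image of $\cO(\ell h_j^*Q+\ell G')$ is a non-zero subsheaf of $\cO(\ell Q)$. By Lemma 1.1, $Q$ is pseudoeffective. Q.E.D.

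{\bf 1.5. Proof of Theorem 1.} Non-singular Fano varieties of dimension $n$ form a bounded family. So we can fix $a$ such that $-aK_X$ is very ample, and treat each of finitely many Hilbert polynomials separately.

Let $\cH$ be the Hilbert scheme containing $X\subset\PP^{r_a-1}$. For $k$ large in terms of the Hilbert polynomial, it is embedded in the projective space of linear forms on
$$R=\Lambda^{r_{ka}}\Sym^k\C^{r_a}.$$
The non-singular Fano varieties form a $GL_{r_a}$-invariant open subset $\cH^\circ\subset\cH$. Choose $d\ge1$ such that $\cH\setminus\cH^\circ$ is cut out, as a set, by the space $I\subset\Sym^dR$ of all forms of degree $d$ vanishing on it. The $GL_{r_a}$-module $I$ is a direct summand of $(\C^{r_a})^{\otimes j}$, where $j=dkr_{ka}$.

Let $R(\cF_a)$ and $I(\cF_a)$ be the associated vector bundles on $B^\circ$. The multiplication $\Sym^k\cF_a\to\cF_{ka}$ gives a map $R(\cF_a)\to\det\cF_{ka}$, which generically is the Hilbert point of $X$. Hence we get a map
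$$\psi\colon\cF_a^{\otimes j}\to I(\cF_a)\to(\det\cF_{ka})^{\otimes d}.$$
It is non-zero, because $X$ is a point of $\cH^\circ$.

If $\psi$ does not vanish along a prime divisor $T$, then the Hilbert point of $X$ specializes along $T$ to a point of $\cH^\circ$, so that $X$ has good reduction there. Therefore $\psi$ vanishes along the strict transform $\Delta_B$ of $\Delta$. By Proposition 1.3,
$$d\,c_1(\cF_{ka})-\Delta_B+ja(q+1)P$$
is pseudoeffective. By Proposition 1.4, so is $C'P-\Delta_B$, for some $C'>0$ bounded in terms of $n$. In particular, $P$ is pseudoeffective. Let $c(n)\ge2$ be an upper bound for $C'$. For $c\ge c(n)$ write
$$K_B+P=\Bigl(K_B+\frac1c\Delta_B\Bigr)+\Bigl(P-\frac1c\Delta_B\Bigr).$$
The second summand is pseudoeffective. Since $(S,\frac1c\Delta)$ is canonical, the first is $\sigma^*(K_S+\frac1c\Delta)$ plus an effective divisor. Now (\ref{goal}) completes the proof. Q.E.D.

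\vspace{0.7cm}
{\bf \S2. Explicit estimates}\vspace{0.3cm}

Here $V/S$ is of type (I), (II) or (III). We compare $\cF_1$ with $\sigma^*\cE$ by means of a local inequality. Its proof uses the smoothness of $V$, but nothing about the special fibres.

{\bf 2.1. The local inequality.} Let $E$ be a prime divisor over $V$ dominating a prime divisor $T\subset B$. Put $v=\ord_E$, so that $v=b\ord_T$ on $\C(S)$ for an integer $b\ge1$. Let $a=a(E,V)$ and $a_T=a(T,S)$ be the discrepancies. For $x\in\cE\otimes\cO_{T,B}$, the number $v(x)$ is the order of $x$ as a section of the pull-back of $\cO(-K_{V/S})$.

{\bf Proposition 2.1.} {\it Every basis $x_0,\dots,x_{e-1}$ of $\cE\otimes\cO_{T,B}$ satisfies}
$$\sum v(x_i)\le ea+ba_T.$$

For a rational differential form $\eta$, let $v(\eta)$ be its order along $E$ as a section of $\Omega^\bullet(\log E)$. Then
$$v(d\phi)\ge v(\phi),\qquad v(\eta\wedge\eta')\ge v(\eta)+v(\eta').$$
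Choose \'etale coordinates $t_1,\dots,t_s$ on $S$ at the generic point of the centre of $T$, with $t_1$ vanishing on that centre. Put $\omega=dt_1\wedge\dots\wedge dt_s$. If $u$ is a local equation of $T$, then $du/u$ has residue $b\ne0$ along $E$. It follows that
$$v(\omega)=b(a_T+1),$$
and that as an ordinary form $\omega$ vanishes along $E$ to order exactly $v(\omega)-1$. A hat over an index will mean that the corresponding factor of a wedge product is omitted.

{\bf 2.2. Proof of Proposition 2.1.} Suppose first that all coordinates of weight one vanish on the centre of $E$. This happens only in case (III), on a section along which $\pi$ is smooth and $x_0,x_1$ are coordinates on the fibres. Then $\omega\wedge dx_0\wedge dx_1$ is, up to a unit for $v$, a generator of $\cO(K_V)$. So $v(x_0)+v(x_1)\le a+1-v(\omega)\le a$.

Otherwise, one of the original coordinates of weight one does not vanish on the centre. We can substitute it for a basis element of value zero, keeping a basis and the same sum. In the corresponding affine chart, $V$ is a hypersurface
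$$f(t,z_0,\dots,z_n)=0.$$
The forms $\pm\omega\wedge dz_{\hat i}/f_{z_i}$ all equal the same generator of $\cO(K_V)$. Put $\nu=\min v(f_{z_i})$ and $\hat a=a+1+\nu-v(\omega)$. Then
\begin{equation}\label{hat}
v(\omega\wedge dz_{\hat i})\ge v(\omega)+\hat a,\quad\mbox{with equality if }v(f_{z_i})=\nu.
\end{equation}
In particular, $\hat a\ge0$.

{\it Step 1: $\hat a\le a$.} We need $\nu\le v(\omega)-1$, and may assume that $\nu>0$. Since $V$ is non-singular, some $f_{t_l}$ is a unit on the centre. Multiplying $df=0$ by $dt_{\hat l}$, we get
$$\pm f_{t_l}\,\omega=\sum f_{z_i}\,dz_i\wedge dt_{\hat l}.$$
So $\omega$ vanishes to order at least $\nu$ as an ordinary form, as required.

{\it Step 2: all basis elements but one.} As $\omega\wedge d\phi=0$ for $\phi\in\C(S)$, both $\nu$ and (\ref{hat}) are preserved by invertible affine changes of the $z_i$ over $\cO_{T,B}$. So we may assume that the remaining $e-1$ basis elements are among the $z_i$, and that $z_0$ is the one of largest value. By the equality case of (\ref{hat}), the values of the other basis elements add up to at most $\hat a$.

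Now add general complex multiples of $z_0$ to $z_1,\dots,z_n$, so that $v(f_{z_0})=\nu$. Let $g\in\cO_{T,B}[z_1,\dots,z_n]$ be the result of putting $z_0=0$ in $f$. Since $f=0$ on $V$, we have $v(z_0)\le v(g)$. Hence
\begin{equation}\label{sum}
\sum v(x_i)\le\hat a+v(g).
\end{equation}

{\it Step 3: differentiation.} Let $\phi\in\C(S)[z_1,\dots,z_n]$. Replacing $dz_i$ by $d\phi$ in $\omega\wedge dz_{\hat0}$ multiplies this form by $\phi_{z_i}$. The resulting form has order at least $v(\omega)+v(\phi)$. Thus
\begin{equation}\label{diff}
v(\phi_{z_i})\ge v(\phi)-\hat a.
\end{equation}
In cases (II) and (III), a second derivative of $g$ is a non-zero constant, so $v(g)\le2\hat a$. In case (II) we get $\sum v(x_i)\le3a\le ea$. In case (III) the only term is $v(z_0)\le2a$. These two cases are complete.

In case (I), let $\gamma$ be the least order along $T$ of a coefficient of $g$. Among the monomials whose coefficients have order $\gamma$, take one of maximal degree. The corresponding derivative of $g$ has value exactly $b\gamma$. By (\ref{diff}), $v(g)\le N\hat a+b\gamma$, whence
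$$\sum v(x_i)\le(N+1)a+b\gamma.$$

{\it Step 4: $\gamma\le a_T$.} Assume that $\gamma>0$. Let $\Phi(t,x)$ be the homogeneous equation of $V$; its derivatives in $t$ are taken in the original trivialization. Since $N\ge3$, over a finite extension of $\C(S)$ there is a point $p\in\PP^N$ with
$$x_0=\Phi_{x_0}=\Phi_{t_1}=0,$$
where $x_0$ is the basis element corresponding to $z_0$. Extend $\ord_T$ to a valuation $v'$ of that field, and define orders of forms as above, so that $v'(\omega)=a_T+1$. Normalize the original coordinates of $p$ to be integral, with one of them equal to 1.

The values of $\Phi(p)$ and of all $\Phi_{x_i}(p)$ are at least $\gamma$. This holds in the new basis, and therefore in the original one. So $p$ specializes to a point of $V$. By smoothness some $\Phi_{t_l}(p)$ is a unit, and $l\ne1$. In the original coordinates,
$$\pm\Phi_{t_l}(p)\,\omega=\Bigl(d(\Phi(p))-\sum\Phi_{x_i}(p)\,dx_i(p)\Bigr)\wedge dt_{\hat l}.$$
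The form $dt_{\hat l}$ contains the factor $dt_1$. Therefore $a_T+1\ge\gamma+v'(t_1)\ge\gamma+1$. Q.E.D.

{\bf 2.3. Proof of Theorem 2.} Take $c=q+1$, with $q$ from Proposition 1.2. Both $\sigma^*\cE$ and $\cF_1$ have generic fibre $H^0(X,-K_X)$. For each $T$, choose a basis $x_i$ of $\cE\otimes\cO_{T,B}$ and integers $k_i$ such that the elements $u^{k_i}x_i$ form a basis of $\cF_1\otimes\cO_{T,B}$. Take $E=E_T$ and put
$$\delta_T=\frac1b\Bigl(a-\frac1e\sum v(x_i)\Bigr).$$
This is zero for almost all $T$, and $\delta_T\ge-a_T/e$ by Proposition 2.1.

As a section of $\cO(-K_{U/B})$, the element $u^{k_i}x_i$ has order $bk_i+v(x_i)-a+ba_T$ along $E_T$. This order is non-negative, because $E_T$ is not a component of $G^+$. So $\sum k_i\ge e(\delta_T-a_T)$, which gives
$$\frac1e\,c_1(\cF_1)\le-\sigma^*\Lambda+K_{B/S}-\sum\delta_TT.$$
By Proposition 1.3, applied to $\cF_1^{\otimes e}\to\det\cF_1$, the class
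\begin{equation}\label{main}
cP-\sigma^*\Lambda+K_{B/S}-\sum\delta_TT
\end{equation}
is pseudoeffective. Hence so is $cP-\sigma^*\Lambda+2K_{B/S}$. Finally,
$$c(K_B+P)=(cP-\sigma^*\Lambda+2K_{B/S})+\sigma^*(cK_S+\Lambda)+(c-2)K_{B/S},$$
and all three summands are pseudoeffective. By (\ref{goal}), the theorem follows. Q.E.D.

\vspace{0.7cm}
{\bf \S3. Log canonical thresholds and pencils of hypersurfaces}\vspace{0.3cm}

We now prove Proposition 1.2 and Theorem 3. For multiplier ideals, Nadel vanishing, restriction and inversion of adjunction, see [22].

{\bf 3.1. Auxiliary facts.} We use four known results.

(A) [13, Theorem 1.8]. Let $(Y,D)$ be a projective $\varepsilon$-lc pair of dimension $n$, and let $H$ be very ample, with $H^n\le r$ and $H-D$ pseudoeffective. Then $(Y,D+tD')$ is log canonical for every effective $\Q$-Cartier $D'$ with $H-D'$ pseudoeffective, where $t=t(n,r,\varepsilon)>0$.

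(B) [20]. An ideal of finite colength at a non-singular point of a surface, of order $e_1$ and Samuel multiplicity $e_2$, satisfies
$$\lct\ge\frac1{e_1}+\frac{e_1}{e_2}\ge\frac2{\sqrt{e_2}}.$$

(C) [19, Proposition 5]. Let $Y$ be a non-singular projective hypersurface with hyperplane class $H$, and let $k<\frac12\dim Y$. An effective cycle of class $\mu H^k$ has multiplicity at most $\mu$ outside a set of dimension $<k$.

(D) [21]. A hypersurface of degree $d$ in $\PP^k$ whose singular locus has dimension at most $j\ge0$ satisfies $\lct\ge\min\{1,(k-j)/d\}$.

The next lemma is a lattice point count of the kind used in [16].

{\bf Lemma 3.1.} {\it Let $I$ be an ideal of finite colength at a non-singular point of a $k$-dimensional variety, and $j\ge1$ an integer. If $\lct(I)<k/j$, then the colength of $I$ is at least $\frac1k\binom{k+j}j$.}

{\bf Proof.} Passing to an initial ideal preserves the colength and does not increase the threshold. So let $I$ be monomial. There are weights $w_i\ge0$ such that every monomial in $I$ has weight greater than $\frac jk\sum w_i$. For a monomial of degree $\le j$, the average weight of its $k$ cyclic shifts is at most $\frac jk\sum w_i$. So each cyclic orbit of such monomials contains one outside $I$. Q.E.D.

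{\bf 3.2. Proof of Proposition 1.2.} We work on the geometric generic fibre, and write $D$ for the average of many general members of $\Sigma|_X$, divided by $m$. The pair $(X,D)$ is $\frac12$-lc. The first claim follows from (A) with $D'=D$ and the boundedness of Fano varieties.

On a del Pezzo surface of degree $d$, the base ideal at any point has $e_1\le m$ and $e_2\le dm^2$. So (B) gives $\lct(X,D)\ge1+1/d$.

On a double space, restrict to the preimage of a general plane through the image of a given point. Then $e_2\le2m^2$, so $\lct(X,D)\ge\sqrt2>4/3$.

Let $X$ be a hypersurface of degree $N\ge14$, and suppose that $(X,\frac32D)$ is not log canonical at $x$. By (C), the intersection of two general members of $\Sigma|_X$ has multiplicity $\le m^2$ outside a set of dimension $\le1$. By (B), applied to surface sections, $(X,2D)$ is log canonical outside that set.

Let $Y$ be a general hyperplane section through $x$. It is non-singular of dimension $k=N-2$, with $K_Y=0$. For small $\varepsilon>0$, the ideal $\cJ=\cJ(Y,(2-\varepsilon)D|_Y)$ has finite colength. By Nadel vanishing this colength is at most $h^0(\cO_Y(2))=\binom{k+3}2$.

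The pair $(Y,\frac32D|_Y)$ is not log canonical at $x$. So some divisor $E$ centred at $x$, of log discrepancy $A$, has $\ord_ED|_Y>\frac23A$. For small $\varepsilon$ this gives $\ord_E\cJ>A/3$, so that $\lct_x\cJ<3\le k/4$. By Lemma 3.1 the colength is at least $\frac1k\binom{k+4}4>\binom{k+3}2$, a contradiction. Q.E.D.

{\bf 3.3. Proof of Theorem 3.} Since $V$ is non-singular, the derivative of its equation in $t$ has no zeros on the singular locus of a fibre $F$. So every fibre has isolated singularities and is integral, and $\Pic V={\mathbb Z}K_V\oplus{\mathbb Z}F$. The $K$-condition says that $l\ge0$ for every mobile system $\Sigma\subset|-mK_V+lF|$.

Suppose there is such a system with $l<0$. Then $K_W+(1+\varepsilon)M_W$ is not pseudoeffective for small $\varepsilon>0$. By [23], its minimal model program ends with a Mori fibre space, on whose fibres this class is negative. If $V/\PP^1$ were rigid, this map would be an isomorphism on the superrigid generic fibre $X$. But there the class is positive. So the $K$-condition is necessary.

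Now assume the $K$-condition. We have $B=\PP^1$, $a_T=0$ and $c=3$. By (\ref{goal}), it suffices to show that $\deg P<2$ is impossible. By the construction of $P$,
$$\deg P=2+\frac lm+\sum_T\frac1{b_T}\Bigl(a(E_T,V)-\frac1m\ord_{E_T}\Sigma\Bigr),$$
where $b_T$ is the multiplicity of $E_T$ in the fibre. So if $\deg P<2$, some $E=E_T$ satisfies $v(D)>a$. Here $D$ is regarded as a divisor on $V$, and the other notation is that of \S2. Let $F$ be the fibre over $T$, and put $A=a+1$.

{\it Step 1: $A\le7b$.} All the $\delta_T$ are non-negative, and so is $\deg\Lambda$, since the discriminant is effective. Thus (\ref{main}) gives $\delta_T<6$.

We sharpen (\ref{sum}). The reduction of $g$ defines a hyperplane section of $F$. Its singular locus has dimension $\le1$, so by (D) its threshold in $\PP^{N-1}$ is at least $1/2$. By inversion of adjunction, the divisor $\{t=0\}+\frac12\{g=0\}$ is log canonical near $t=0$ in the space with coordinates $t,z_1,\dots,z_n$. By (\ref{hat}), the restriction of $v$ to this space has log discrepancy $b+\hat a$. Hence $v(g)\le2\hat a$ and $\sum v(x_i)\le3a$. As $e\ge31$, we obtain $\frac9{10}a<6b$, and so $A\le7b$.

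{\it Step 2: $b\ge5$.} Apply (C) to a general hyperplane section of $F$. It shows that outside a set $Z\subset F$ of dimension $\le1$, the fibre is non-singular and $D|_F$ has multiplicity $\le1$. So $(V,F+D)$ is log canonical near $F\setminus Z$. Since $v(F+D)>b+a\ge A$, the centre of $E$ lies in $Z$. Therefore $A\ge N-1\ge29$, and $b\ge5$.

{\it Step 3: the contradiction.} Steps 1 and 2 give
$$v(F+D)-A>b-1\ge\frac4{35}A,\qquad v(F)=b>\frac4{35}A.$$
So for small $\varepsilon$ the ideal $I=\cJ(V,(1-\varepsilon)(F+D))+\cO(-F)$ satisfies $\lct_xI<35/4$ at a point $x$ of the centre of $E$.

Over a small neighbourhood of $T$, cut $V$ by a general hyperplane through $x$. We get a non-singular variety $Y$ of dimension $k=N-1$, with $K_Y$ relatively trivial. The ideal $\cJ=\cJ(Y,(1-\varepsilon)(F+D)|_Y)$ defines a subscheme that meets $F$ in a finite set. After shrinking, this subscheme is finite over the base. By relative Nadel vanishing, $R^1\pi_*(\cJ\otimes\cO_Y(1))=0$. Since $\pi_*\cO_Y(1)$ is free of rank $N$, the ideal $\cJ+(t)$ has colength at most $N$.

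By the restriction theorem $\cJ+(t)\subset I\cO_Y$, so its threshold at $x$ is less than $35/4<k/3$. By Lemma 3.1 its colength is at least $\frac1k\binom{k+3}3>N$. This contradiction proves the theorem. Q.E.D.

{\bf 3.4. How sharp are the conditions?} A non-singular hypersurface of bidegree $(l,N)$ in $\PP^s\times\PP^N$ with $l\le s$ is not rigid, as its second projection shows. So for these varieties Theorem 2 is optimal up to the factor $c$. For general members with $s$ small compared with $N^2$, a sharper bound is given in [5].

Some restriction on $N$ is needed in Theorem 3.

{\bf Example 3.1.} Consider the $\PP^3$-bundle over $\PP^1$ in which the coordinates $x_1,x_2,x_3$ have class $H$ and $x_0$ has class $H-2F$. Let $V\in|3H|$ be given by
$$x_1x_3^2+x_1^3+x_2^3+(t_0^6+t_1^6)x_0^3=0.$$
It is non-singular, and $-K_V=H$. After a constant linear change, the generic fibre becomes $x^3+y^3+z^3+(1+t^6)w^3=0$. It has Picard number one by Segre's criterion, because $1+t^6$ is not a cube. All fibres are integral, so $\Pic V={\mathbb Z}H\oplus{\mathbb Z}F$.

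The divisor $Q=\{x_0=0\}$ is swept out by sections on which $H$ has degree zero. So $Q$ is a fixed component of every non-empty system $|mH+lF|$ with $l<0$. Thus the $K$-condition holds.

In the chart $x_0=t_0=1$, the function $\lambda=x_1$ defines a second fibration, with generic fibre
$$\lambda x_3^2+x_2^3+\lambda^3+1+t_1^6=0.$$
This is a non-singular del Pezzo surface of degree 1 over $\C(\lambda)$, with an irreducible anticanonical curve removed. The chart has trivial Picard group, since $Q$ and $F$ generate $\Pic V$. Hence the del Pezzo surface has Picard number one. So $V$ is birational to a Mori fibre space with fibres of degree 1, and it is not birationally rigid.

We do not know whether the $K$-condition is sufficient for $4\le N\le29$, nor how the best constant $c(n)$ in Theorem 1 grows with $n$.

\vspace{0.7cm}
{\bf References}\vspace{0.3cm}

{\small\setlength{\parindent}{0pt}
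1. Pukhlikov A.V., On the multiplicity of solutions of a system of algebraic equations, arXiv:1205.1995.

2. Pukhlikov A.V., Birationally rigid varieties with a pencil of Fano double covers. II, Sb. Math. {\bf195} (2004), 1665--1702.

3. Sarkisov V.G., On conic bundle structures, Math. USSR Izv. {\bf20} (1983), 355--390.

4. Pukhlikov A.V., Birational automorphisms of three-dimensional algebraic varieties with a pencil of del Pezzo surfaces, Izv. Math. {\bf62} (1998), 115--155.

5. Pukhlikov A.V., Birationally rigid Fano fibre spaces. II, arXiv:1407.0687.

6. Pukhlikov A.V., Birationally rigid Fano-Mori fibre spaces, arXiv:2305.16219.

7. Grinenko M.M., On a rigidity criterion for del Pezzo fibrations over $\PP^1$, arXiv:math/9911210.

8. Brown G., Corti A., Zucconi F., Birational geometry of 3-fold Mori fibre spaces, arXiv:math/0307301.

9. Abban H., Singular del Pezzo fibrations and birational rigidity, arXiv:1401.1642.

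10. Krylov I., Okada T., Stable rationality of del Pezzo fibrations of low degree over projective spaces, arXiv:1701.08372.

11. Viehweg E., Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces, Adv. Stud. Pure Math. {\bf1} (1983), 329--353.

12. Dutta Y., Murayama T., Effective generation and twisted weak positivity of direct images, Algebra Number Theory {\bf13} (2019), arXiv:1712.08723.

13. Birkar C., Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. {\bf193} (2021), 347--405.

14. Codogni G., Patakfalvi Z., Positivity of the CM line bundle for families of K-stable klt Fano varieties, Invent. Math. {\bf223} (2021), 811--894.

15. de Fernex T., Birationally rigid hypersurfaces, Invent. Math. {\bf192} (2013), 533--566; erratum, {\bf203} (2016), 675--680.

16. Zhuang Z., Birational superrigidity and K-stability of Fano complete intersections of index 1, Duke Math. J. {\bf169} (2020), 2205--2229.

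17. Pukhlikov A.V., Birationally Rigid Varieties, Amer. Math. Soc., 2013.

18. Iskovskikh V.A., Factorization of birational maps of rational surfaces from the viewpoint of Mori theory, Russian Math. Surveys {\bf51} (1996), 585--652.

19. Pukhlikov A.V., Birationally rigid Fano hypersurfaces, Izv. Math. {\bf66} (2002), 1243--1269.

20. Demailly J.-P., Pham H.H., A sharp lower bound for the log canonical threshold, Acta Math. {\bf212} (2014), 1--9.

21. de Fernex T., Ein L., Musta\c t\u a M., Bounds for log canonical thresholds with applications to birational rigidity, Math. Res. Lett. {\bf10} (2003), 219--236.

22. Lazarsfeld R., Positivity in Algebraic Geometry II, Springer-Verlag, 2004.

23. Birkar C., Cascini P., Hacon C., McKernan J., Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf23} (2010), 405--468.
}

\end{document}
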